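\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Msp}{\mathscr{N}_+}
\newcommand{\Hf}{\mathsf{H}}
\newcommand{\HL}{\mathsf{HL}}
\newcommand{\Bk}{\mathsf{B}}
\newcommand{\Ent}{\mathsf{Ent}}
\newcommand{\cost}{\mathsf{I}}
\newcommand{\Ebm}{\mathcal{E}_{\mathrm{bm}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\PP}{\mathbf{P}}
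\newcommand{\ind}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}

\title[The Jensen--Varadhan functional and the directed landscape]{The Jensen--Varadhan functional and the marginals of the LDP for the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60F10, 35L65}
\keywords{Burgers' equation, directed landscape, entropy production, KPZ fixed point, large deviations}

\begin{document}

\begin{abstract}
We prove that the KPZ fixed point, started from general initial data and viewed as a function of time and space, satisfies an upper-tail LDP whose rate function is the Jensen--Varadhan functional, the positive entropy production of a weak solution of Burgers' equation.
No piecewise smoothness is assumed, and the functional does not have to be relaxed.
Every profile of finite rate is produced by exactly one metric of least cost, for which we give a formula.
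We deduce the limit shape of the whole directed landscape when the parabolic Airy process is conditioned on any profile of finite rate; Das and Tsai had obtained it for piecewise linear or quadratic profiles.
We also find the fixed-time rate function for general initial data, and we prove the two conjectures of Das and Tsai.
The proof combines the metric-level LDP of Das, Dauvergne, and Vir\'ag with a sharp $L^1$ bound on the distance between a weak solution and the Hopf--Lax solution.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

The directed landscape $\cL$, constructed by Dauvergne, Ortmann, and Vir\'ag \cite{DOV}, is the conjectural scaling limit of the random metrics in the Kardar--Parisi--Zhang (KPZ) universality class.
It is a random continuous function on $\R^4_\uparrow:=\{(s,y;t,x):s<t\}$.
The process $\cL(0,0;1,\cdot)$ is the parabolic Airy process, and maximizing $g(z)+\cL(0,z;t,x)$ over $z$ gives the KPZ fixed point with initial data $g$ \cite{MQR,NQR}.
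This paper determines the upper-tail rate functions of these marginals, and the shape that the landscape takes when they deviate.

We start from the large deviation principle (LDP) of Das, Dauvergne, and Vir\'ag \cite{DDV}.
Let $\cE$ be the space of continuous functions $e:\R^4_\uparrow\to\R$ with $e(p;q)+e(q;r)\le e(p;r)$, under uniform convergence on bounded sets.
Put
\[
	\cL_\eps(s,y;t,x):=\eps\cL(s,\eps^{-1/2}y;t,\eps^{-1/2}x),
	\qquad
	d(s,y;t,x):=-\frac{(x-y)^2}{t-s}.
\]
A \textbf{path} is an $H^1$ function on a compact time interval.
A \textbf{density} is a Borel function $\rho:\R^2\to[0,\infty)$ that vanishes off the graphs of countably many paths and has $\int\dd t\sum_x\rho(t,x)^{3/2}<\infty$.
After cutting the paths, we may assume that no two of them meet at a time interior to both domains.
A density defines two measures on $\R^2$,
\begin{equation}\label{e.measures}
	\mu(A):=\int\dd t\sum_{x}(\rho\ind_A)(t,x),
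	\qquad
	\cost_\mu(A):=\frac43\int\dd t\sum_{x}(\rho^{3/2}\ind_A)(t,x).
\end{equation}
Let $\Msp$ be the set of all such $\mu$.
We write $\rho=\rho_\mu$, which $\mu$ determines up to a null set of times, and $I(\mu):=\cost_\mu(\R^2)$.
Define the length of a path and the metric of $\mu$ by
\begin{equation}\label{e.metric}
	|\eta|_\mu:=\int\dd r\,\big(\rho_\mu(r,\eta(r))-\dot\eta(r)^2\big),
	\qquad
	e_\mu(s,y;t,x):=\sup_\eta|\eta|_\mu,
\end{equation}
where $\eta$ ranges over paths from $(s,y)$ to $(t,x)$.
A rate function is \textbf{good} if its sublevel sets are compact.
The following is all the probabilistic input that we use.

\begin{thm}[\cite{DDV}]\label{t.ddv}
\leavevmode
\begin{enumerate}
\item As $\eps\to0$, $\cL_\eps$ satisfies the LDP in $\cE$ with speed $\eps^{-3/2}$ and a good rate function. The map $\mu\mapsto e_\mu$ is a bijection from $\Msp$ onto the metrics of finite rate, and the rate of $e_\mu$ is $I(\mu)$.
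\item For $\mu\in\Msp$, the supremum in \eqref{e.metric} is attained; a maximizer is called a \textbf{geodesic}. For every path $\eta$, the length $|\eta|_\mu$ is the infimum of $\sum_i e_\mu(r_{i-1},\eta(r_{i-1});r_i,\eta(r_i))$ over all partitions $(r_i)$ of its domain.
\end{enumerate}
\end{thm}

Das and Tsai \cite[Theorem~1.1]{DT} minimized $I(\mu)$ under the constraint that $e_\mu(0,0;1,\cdot)=f$ on a finite union of compact intervals.
They found the minimum and the optimal height function $e_\mu(0,0;\cdot,\cdot)$, and they proved that the minimizer is unique when $f$ is piecewise linear or quadratic.
Their proof works with piecewise smooth solutions of Burgers' equation.
We remove the restriction on $f$, allow general initial data, and allow the constraint to involve all times.

\subsection{Result for space-time profiles}
Throughout, the initial data $g:\R\to[-\infty,\infty)$ is upper semicontinuous, is not identically $-\infty$, and satisfies $g(z)\le C+a_0z^2$ for some $C<\infty$ and $a_0\in[0,1)$.
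For $(t,x)\in(0,1]\times\R$ put
\[
	\Hf^g[\mu](t,x):=\sup_z\{g(z)+e_\mu(0,z;t,x)\},
	\qquad
	\cH^g_\eps(t,x):=\sup_z\{g(z)+\cL_\eps(0,z;t,x)\}.
\]
Thus $\cH^g_\eps$ is the scaled KPZ fixed point.
We abbreviate $h(t):=h(t,\cdot)$.

A continuous function $h$ on a strip $S=(a,b)\times\R$ is a \textbf{weak solution} if, in the sense of distributions,
\begin{equation}\label{e.hj}
	u:=\partial_xh\in L^4_\loc(S),
	\qquad
	\partial_th=\tfrac14u^2.
\end{equation}
Then $u$ solves Burgers' equation $\partial_tu=\frac14\partial_x(u^2)$.
The \textbf{entropy production} of $h$ is the distribution
\[
	\Pi[h]:=\partial_t\big(\tfrac14u^2\big)-\partial_x\big(\tfrac1{12}u^3\big).
\]
Let $\Ent_\pm(h)$ be the supremum of $\pm\langle\Pi[h],\theta\rangle$ over $\theta\in C_c^\infty(S)$ with $0\le\theta\le1$.
If either quantity is finite, then $\Pi[h]$ is a Radon measure, and $\Ent_\pm(h)$ are the masses of its positive and negative parts $\Pi_\pm[h]$.
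We say that $h\in C((0,1]\times\R)$ \textbf{has initial data $g$} if $\limsup_{(t,x)\to(0,z)}h(t,x)=g(z)$ for every $z$.
The \textbf{Jensen--Varadhan functional} on $C((0,1]\times\R)$ is
\[
	J_g(h):=
	\begin{cases}
		\Ent_+(h) & \text{if $h$ is a weak solution on $(0,1)\times\R$ with initial data $g$},\\
		\infty & \text{otherwise}.
	\end{cases}
\]

The optimal measure is described by the excess of $h$ over the Hopf--Lax evolution.
With $\HL_\tau[\psi](x):=\sup_y\{\psi(y)-(x-y)^2/\tau\}$, set
\begin{equation}\label{e.rhoh}
	\Delta_r(t,x):=h(t,x)-\HL_r[h(t-r)](x),
	\qquad
	\rho_h(t,x):=\liminf_{r\downarrow0}\frac{\Delta_r(t,x)}{r}
\end{equation}
for $t\in(0,1)$, and $\rho_h:=0$ at other times.
Call $(t,x)$ a \textbf{non-entropy shock} of $h$ if there are numbers $u_->u_+$ such that, locally uniformly in $(s,y)$ as $r\downarrow0$,
\begin{equation}\label{e.shock}
	\frac{h(t+rs,x+ry)-h(t,x)}{r}\longrightarrow\min_\pm\big\{u_\pm y+\tfrac14u_\pm^2s\big\}.
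\end{equation}

\begin{thm}\label{t.main}
Let $h\in C((0,1]\times\R)$.
\begin{enumerate}
\item\label{t.main.inf} With $\inf\emptyset:=\infty$,
\begin{equation}\label{e.main}
	\inf\big\{I(\mu):\mu\in\Msp,\ \Hf^g[\mu]=h\big\}=J_g(h).
\end{equation}
\item\label{t.main.measure} Suppose $J_g(h)<\infty$. Up to a null set of times, $\rho_h$ is the density of a measure $\mu_h\in\Msp$. This measure is the unique minimizer in \eqref{e.main}, and $\Pi_+[h]=\cost_{\mu_h}$.
For a.e.\ $t$, the value $\rho_h(t,x)$ is $\frac1{16}(u_--u_+)^2$ if $(t,x)$ is a non-entropy shock and is zero for all other $x$.
\item\label{t.main.compare} Every $\mu\in\Msp$ with $\Hf^g[\mu]=h$ satisfies $\mu\ge\mu_h$, and the two measures agree on the non-entropy shocks of $h$.
\end{enumerate}
\end{thm}

For the piecewise smooth solutions of \cite{DT}, the identity $\Pi_+[h]=\cost_{\mu_h}$ shows that $\mu_h$ is the measure denoted there by $\mathsf M_{\mathsf{non}}[h]$.
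Part~\eqref{t.main.compare} therefore proves \cite[Conjecture~2.7]{DT}, without the smoothness assumed in that conjecture.

\begin{cor}\label{c.main}
\leavevmode
\begin{enumerate}
\item\label{c.main.ldp} $\cH^g_\eps$ satisfies the LDP in $C((0,1]\times\R)$, under locally uniform convergence, with speed $\eps^{-3/2}$ and good rate function $J_g$.
\item\label{c.main.shape} Suppose $J_g(h)<\infty$. Let $\mu_*:=\mu_h$, and let $\cT(r)$ be the event that $|\cH^g_\eps-h|<r$ on $[r,1]\times[-1/r,1/r]$. For every bounded $B\subset\R^4_\uparrow$ and every $r'>0$,
\begin{equation}\label{e.shape}
	\limsup_{r\to0}\limsup_{\eps\to0}\eps^{3/2}\log\PP\Big[\sup_B|\cL_\eps-e_{\mu_*}|\ge r'\,\Big|\,\cT(r)\Big]<0.
\end{equation}
\end{enumerate}
\end{cor}

\subsection{Result for wedge initial data}
For $\phi:\R\to\R$ nonnegative and locally absolutely continuous, let
\[
	Q(\phi):=\int_\R\dd x\,\big(\tfrac14\phi'(x)^2+\phi(x)\big),
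\]
and let $Q(\phi):=\infty$ for all other $\phi$.
The function $\phi$ represents the height above a parabola.
If it has compact support and $f=\phi-x^2$, integration by parts gives $Q(\phi)=\frac14\int\dd x\,(f'^2-4x^2)$, which is the functional used in \cite{DT}.
Define the backward Hopf--Lax evolution
\begin{equation}\label{e.bk}
	\Bk_z[\phi](t,x):=\inf_y\Big\{\phi(y)-(y-z)^2+\frac{(x-y)^2}{1-t}\Big\},\qquad 0<t<1,
\end{equation}
and $\Bk_z[\phi](1,x):=\phi(x)-(x-z)^2$.
Given a nonempty closed set $\Lambda\subset\R$ and $f:\Lambda\to\R$, put
\[
	\Ebm(\Lambda,f):=\inf\{Q(\phi):\phi(x)-x^2=f(x)\text{ for all }x\in\Lambda\}.
\]
When this is finite it has a unique minimizer $\phi_*$, and for bounded $\Lambda$ it agrees with the quantity of the same name in \cite{DT}; see Section~\ref{s.Q}.

\begin{thm}\label{t.wedge}
For every such $\Lambda$ and $f$,
\begin{equation}\label{e.wedge}
	\inf\big\{I(\mu):\mu\in\Msp,\ e_\mu(0,0;1,\cdot)=f\text{ on }\Lambda\big\}=\Ebm(\Lambda,f).
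\end{equation}
Whenever this is finite, the left side has exactly one minimizer, namely $\mu_*:=\mu_{h_*}$ with $h_*:=\Bk_0[\phi_*]$.
\end{thm}

\begin{cor}\label{c.wedge}
If $\Ebm(\Lambda,f)<\infty$, then \eqref{e.shape} holds for this $\mu_*$, with $\cT(r)$ the event that $|\cL_\eps(0,0;1,\cdot)-f|<r$ on $\Lambda\cap[-1/r,1/r]$.
\end{cor}

For the sets $\Lambda$ in \cite{DT}, finiteness means that $f\in H^1$ on each interval and $f\ge-x^2$.
So the uniqueness in \cite[Theorem~1.1(2)]{DT} and the limit shape in \cite[Corollary~1.2(2)]{DT} hold for every $f$ of finite rate.

\subsection{Examples}

\begin{ex}
Let $g\equiv0$ and $h(t,x)=(\beta t-2\sqrt\beta|x|)_+$ with $\beta>0$.
There is a non-entropy shock along $x=0$, and there are entropy shocks along $|x|=\sqrt\beta\,t/2$.
Only the first contributes: $\rho_h=\beta\ind_{x=0}$ for $0<t<1$, and $J_g(h)=\frac43\beta^{3/2}$.
\end{ex}

\begin{ex}
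Let $\Lambda=\R$ and $f=\phi-x^2$, where $\phi(x)=\sum_{i\ge1}(\sqrt{\beta_i}-|x-\alpha_i|)_+^2$, the summands have disjoint supports, and $\sum_i\beta_i^{3/2}<\infty$.
From \eqref{e.bk} one finds $h_*(t,x)=-x^2/t+t\phi(x/t)$.
The minimizer has density $\beta_i$ on the line $x=\alpha_it$, $0\le t\le1$, for each $i$.
These infinitely many shocks may accumulate.
\end{ex}

\subsection{Result for general initial data}
Let $Z:=\{z:g(z)>-\infty\}$.
We consider families $(\phi_z)_{z\in Z}$ of nonnegative functions.
If $\sum_zQ(\phi_z)<\infty$, all but countably many of them vanish.

\begin{thm}\label{t.general}
For every nonempty $\Lambda\subset\R$ and $f:\Lambda\to\R$,
\begin{equation}\label{e.general}
\begin{split}
	&\inf\big\{I(\mu):\mu\in\Msp,\ \Hf^g[\mu](1)=f\text{ on }\Lambda\big\}\\
	&\qquad=\inf\Big\{\sum_{z\in Z}Q(\phi_z):\ \sup_{z\in Z}\{g(z)-(x-z)^2+\phi_z(x)\}=f(x)\text{ for all }x\in\Lambda\Big\}.
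\end{split}
\end{equation}
When finite, both infima are attained.
The minimizers on the left are exactly the measures $\mu_h$ with $h=\sup_z\{g(z)+\Bk_z[\phi_z]\}$, where $(\phi_z)$ is a minimizer on the right.
\end{thm}

For finite $Z$ and $\Lambda$, formula \eqref{e.general} is \cite[Conjecture~1.7]{DT}; the compact support required there costs nothing, by Section~\ref{s.Q}.
The minimizer need not be unique.
For instance, if $Z=\{\pm1\}$, $g(\pm1)=0$, $\Lambda=\{0\}$, and $f(0)>-1$, then either wedge can be the one that is lifted.

\subsection{Some related literature}
Jensen \cite{Jen} and Varadhan \cite{Var} proposed positive entropy production as the rate function of the totally asymmetric simple exclusion process (TASEP).
They proved the upper bound, and the lower bound near special solutions; see \cite{BBMN} for the corresponding $\Gamma$-convergence problem.
Quastel and Tsai \cite{QT} proved the full LDP for TASEP, with a rate function defined as the lower limit of the Jensen--Varadhan functional along a class of elementary solutions.
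Their fixed-time rate function is the TASEP analog of \eqref{e.general}.
The difficulty of approximating a general weak solution together with its entropy production is described as a major open problem in \cite{DT}.
Corollary~\ref{c.main} establishes the unrelaxed functional for the KPZ fixed point.
We do not treat TASEP.

Several ingredients come from \cite{DT}: the description of the optimal density by $\frac1{16}(u_--u_+)^2$, the role of the backward Hopf--Lax evolution, the entropy balance in Lemma~\ref{l.cone} (which they trace to \cite{QT}), and the splitting of a measure according to the starting points of geodesics.

On the analytic side, Panov \cite{Pan} and De~Lellis, Otto, and Westdickenberg \cite{DOW} showed that one entropy inequality characterizes entropy solutions, the latter in the class $L^4_\loc$ used in \eqref{e.hj}.
Lamy and Otto \cite{LO} made this quantitative, bounding the local sup distance to the viscosity solution by $\Ent_+^{1/8}$.
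Testing the entropy production against a function of the difference of two height functions, as we do in Lemma~\ref{l.divcurl}, is the div-curl idea of \cite{DOW,LO}.
Marconi \cite{Mar} proved that the entropy production of a bounded solution is concentrated on countably many curves, assuming that \emph{every} convex entropy has finite production; see also \cite{AMT}.
Theorem~\ref{t.main} gives such a concentration for $\Pi_+[h]$ from the finiteness of $\Ent_+(h)$ alone, which to our knowledge is new.
In our proof the curves come from the compactness in Theorem~\ref{t.ddv}.

Other work on upper-tail conditioning includes limit shapes for the KPZ equation \cite{GH,LT}, conditional fluctuations of the KPZ fixed point \cite{LW,LLY}, and deviations of the directed geodesic \cite{DDV,Spi}.

\subsection*{Outline}
Section~\ref{s.burgers} proves the key inequality for weak solutions and explains the strategy.
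Section~\ref{s.tools} passes from measures to weak solutions and back.
Section~\ref{s.proofs} proves the results stated above.

\section{Burgers' equation and Kruzhkov entropy production}\label{s.burgers}

\subsection{Weak solutions of Burgers' equation}
Every weak solution satisfies the \textbf{Hopf--Lax inequality}
\begin{equation}\label{e.hl}
	h(t,x)\ge h(s,y)+d(s,y;t,x),\qquad s<t.
\end{equation}
Indeed, by Jensen's inequality a mollification $\tilde h$ has $\partial_t\tilde h\ge\frac14(\partial_x\tilde h)^2$, so its derivative along a line of velocity $v$ is at least $-v^2$.
Inequality \eqref{e.hl} also limits the growth of $h$:
\begin{equation}\label{e.growth}
	h(s,y)\le h(t,0)+\frac{y^2}{t-s},\qquad s<t.
\end{equation}

\begin{lem}\label{l.local}
Let $h\in C((0,1]\times\R)$ satisfy \eqref{e.hl}, and let $T<1$ and $R<\infty$.
There is $C<\infty$ such that $|x-y|\le C\sqrt{t-s}$ whenever $0<s<t\le T$, $|x|\le R$, and $h(s,y)+d(s,y;t,x)\ge-R$.
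\end{lem}
\begin{proof}
By \eqref{e.growth}, $(x-y)^2/(t-s)\le R'+y^2/(1-s)$ with $R':=R+|h(1,0)|$.
Since $(t-s)/(1-s)\le T$, we get $(x-y)^2\le R'+Ty^2$, so $y$ is bounded.
Insert this bound in the first inequality.
\end{proof}

We use two classical facts; see \cite[Sections~3.3--3.4]{Eva} and \cite[Chapter~11]{Daf}.
Let $\psi$ be continuous on a closed interval, possibly $\R$, and equal to $-\infty$ elsewhere.
Suppose that $\bar h(\tau,x):=\HL_\tau[\psi](x)$ has locally bounded maximizers for $0<\tau<\tau_0$.
\begin{enumerate}
\item[(H1)] $\bar h$ is a locally Lipschitz weak solution, $\bar h(\tau,x)+x^2/\tau$ is convex in $x$, and $\Pi[\bar h]\le0$.
\item[(H2)] If $\psi$ is locally Lipschitz on $\R$, then $\partial_x\bar h(\tau)\to\psi'$ a.e.\ as $\tau\downarrow0$. Moreover $|\partial_x\bar h(\tau,x)|$ is at most the Lipschitz constant of $\psi$ near the maximizer.
\end{enumerate}
Finally, the \textbf{time reversal} $-h(c-t,x)$ of a weak solution is a weak solution, and its entropy production is the reflection of $-\Pi[h]$.

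\subsection{Kruzhkov entropy}

\begin{lem}\label{l.divcurl}
Let $h,\bar h$ be weak solutions on a strip whose entropy productions $\Pi,\bar\Pi$ are Radon measures.
Put $k:=h-\bar h$, $u:=\partial_xh$, and $\bar u:=\partial_x\bar h$.
For $\varphi\in C^1(\R)$ and Lipschitz $\chi$ with compact support in the strip,
\begin{equation}\label{e.divcurl}
\begin{split}
	\frac1{48}\iint\chi\,\varphi'(k)(u-\bar u)^4
	={}&\int\chi\,\varphi(k)\,\dd(\Pi-\bar\Pi)\\
	&+\iint\varphi(k)\Big(\partial_t\chi\,\frac{u^2-\bar u^2}4-\partial_x\chi\,\frac{u^3-\bar u^3}{12}\Big).
\end{split}
\end{equation}
\end{lem}
\begin{proof}
The function $\zeta:=\chi\varphi(k)$ is continuous and compactly supported, with $\partial_t\zeta\in L^2$ and $\partial_x\zeta\in L^4$.
Since $u^2,\bar u^2\in L^2_\loc$ and $u^3,\bar u^3\in L^{4/3}_\loc$, mollifying $\zeta$ shows that
\[
	\int\zeta\,\dd(\Pi-\bar\Pi)=\iint\Big(-\partial_t\zeta\,\frac{u^2-\bar u^2}4+\partial_x\zeta\,\frac{u^3-\bar u^3}{12}\Big).
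\]
Now use $\partial_tk=\frac14(u^2-\bar u^2)$, $\partial_xk=u-\bar u$, and
\[
	\tfrac1{12}(u-\bar u)(u^3-\bar u^3)-\tfrac1{16}(u^2-\bar u^2)^2=\tfrac1{48}(u-\bar u)^4.\qedhere
\]
\end{proof}

The next inequality is the key to the paper.
It is an equality for $h=\Bk_0[(\sqrt\beta-|\cdot|)_+^2]$.

\begin{prop}\label{p.key}
Let $h$ be a weak solution on $(a,b)\times\R$ with $\Ent_+(h)<\infty$.
For $a<s<t<b$,
\begin{equation}\label{e.key}
	\int_\R\dd x\,\big(h(t,x)-\HL_{t-s}[h(s)](x)\big)\le\int_{(s,t)\times\R}(t-r)\,\Pi_+[h](\dd r\,\dd x).
\end{equation}
\end{prop}
\begin{proof}
Fix $t'\in(t,b)$.
By \eqref{e.growth}, $h(r,x)\le h(t',0)+x^2/(t'-r)$ for $r\le t$.
In particular $\psi:=\HL_{t-s}[h(s)]$ is continuous, and $\psi\le h(t)$ by \eqref{e.hl}.
Fix $R<\infty$, and for $r<t$ define
\[
	\bar h(r,x):=\min_{|y|\le R}\Big\{\psi(y)+\frac{(x-y)^2}{t-r}\Big\},\qquad k:=h-\bar h.
\]
By (H1) and time reversal, $\bar h$ is a weak solution with $\Pi[\bar h]\ge0$.
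The definition of $\psi$ gives $k(s,\cdot)\le0$.

Fix $t_1\in(s,t)$ and $\delta>0$.
Since $t<t'$, we have $k(r,x)\to-\infty$ as $|x|\to\infty$, uniformly in $r\in[s,t_1]$.
So $K:=\{k\ge\delta\}\cap([s,t_1]\times\R)$ is a compact subset of $(s,t)\times\R$.
Take $\chi_0\in C_c^\infty((s,t)\times\R)$ with values in $[0,1]$ and equal to $1$ near $K$.
Take a nondecreasing $C^1$ function $\varphi:\R\to[0,1]$ that vanishes on $(-\infty,\delta]$, and let $\Phi(\alpha):=\int_0^\alpha\varphi$.

Apply \eqref{e.divcurl} with $\chi=(t_1-r)_+\chi_0$.
The left side is nonnegative.
The first term on the right is at most the right side of \eqref{e.key}, because $\Pi[\bar h]\ge0$.
The second term is
\[
	-\int_s^{t_1}\dd r\int\dd x\,\varphi(k)\,\partial_rk=-\int\dd x\,\Phi(k(t_1,x)).
\]
Letting $\varphi\uparrow\ind_{(0,\infty)}$, with $\delta\downarrow0$, we find that $\int k(t_1,x)_+\,\dd x$ is at most the right side of \eqref{e.key}.
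For $|x|\le R$ we have $k(t_1,x)\ge h(t_1,x)-\psi(x)$.
Let $t_1\uparrow t$ and then $R\to\infty$.
\end{proof}

For wedge data we also need the entropy balance of \cite[Proposition~2.6]{DT}, in the following form.

\begin{lem}\label{l.cone}
Let $h\in C((0,1]\times\R)$ be a weak solution on $(0,1)\times\R$ with $\Ent_+(h)$ or $\Ent_-(h)$ finite.
Suppose that, for some $c$, we have $h=-x^2/t$ on $\{|x|>ct\}$ and $u$ is bounded on $\{|x|\le ct\}$.
Suppose that $\phi:=h(1)+x^2\ge0$.
Then $\Ent_\pm(h)$ are both finite and
\[
	\Ent_+(h)-\Ent_-(h)\ge Q(\phi),
\]
with equality if $u(t)\to\partial_xh(1)$ in $L^2[-c,c]$ as $t\uparrow1$.
\end{lem}
\begin{proof}
Put $E(t):=\frac14\int\dd x\,(u^2-4x^2/t^2)$, so that $|E(t)|\le Ct$.
The solution $-x^2/t$ is smooth and has no entropy production.
Hence $\int\theta(t)\,\dd\Pi[h]=-\int\theta'E$ for $\theta\in C^\infty_c(0,1)$.
Let $\theta\uparrow1$ through cutoffs that first increase and then decrease.
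Then $\Ent_+(h)-\Ent_-(h)$ is the limit of averages of $E$ near $t=1$, and is finite.
Since $h(t)\to h(1)$ uniformly on $[-c,c]$, lower semicontinuity gives $\liminf_{t\uparrow1}E(t)\ge Q(\phi)$.
Under the extra assumption, $E(t)\to Q(\phi)$.
\end{proof}

\subsection{Idea of the proof}
The proof of Theorem~\ref{t.main} has three steps, all based on the excess $\Delta_r$ in \eqref{e.rhoh}.

Suppose first that $h=\Hf^g[\mu]$.
Completing a square along paths bounds $\Delta_r$ in terms of $\mu$, and the identity
\begin{equation}\label{e.calib}
	\int_\R\dd v\,(\rho-v^2)_+=\tfrac43\rho^{3/2}
\end{equation}
turns this into $\Pi[h]\le\cost_\mu$ (Proposition~\ref{p.forward}).

Conversely, suppose that $J_g(h)<\infty$.
By \eqref{e.key}, the excess over a time step $r$ has $L^1$ norm at most $r$ times the positive entropy production during that step.
We make up for it by planting short line segments, at a total cost of at most $400\,\Ent_+(h)$.
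As $r\to0$, compactness gives a measure $\nu$ that accounts for all the growth of $h$ (Proposition~\ref{p.dominate}).

The constant $400$ does not matter, because $\nu$ serves only to provide curves.
Blowing up along them shows that the part of $\nu$ that is needed is $\mu_h$ (Proposition~\ref{p.reconstruct}).
A second use of \eqref{e.key} then gives $I(\mu_h)\le\Ent_+(h)$.

\section{Tools}\label{s.tools}

\subsection{From measures to weak solutions}
For $\mu\in\Msp$ let $m_\mu(t):=\sup_x\rho_\mu(t,x)$.
By \eqref{e.metric} and H\"older's inequality,
\begin{equation}\label{e.basic}
	0\le(e_\mu-d)(s,y;t,x)\le\int_s^tm_\mu\le(t-s)^{1/3}\big(\tfrac34I(\mu)\big)^{2/3}.
\end{equation}
Let $h=\Hf^g[\mu]$.
By \eqref{e.basic} and the assumptions on $g$, the supremum defining $h(t,x)$ is attained, the maximizers are locally bounded, and $h\in C((0,1]\times\R)$.
Also $\HL_t[g]\le h(t)\le\HL_t[g]+\int_0^tm_\mu$, so $h$ has initial data $g$.
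Splitting paths at time $s$ gives
\begin{equation}\label{e.dpp}
	h(t,x)=\sup_y\{h(s,y)+e_\mu(s,y;t,x)\},\qquad 0<s<t\le1,
\end{equation}
and in particular \eqref{e.hl}.

At a point $(t,x)$ on one of the paths $\gamma$ that carry $\mu$, let $\sigma(t,x):=\dot\gamma(t)$.
Two paths have the same derivative a.e.\ on the set where they agree.
So every path $\eta$ has $\dot\eta(t)=\sigma(t,\eta(t))$ for a.e.\ $t$ with $\rho_\mu(t,\eta(t))>0$.
Call $\mu$ \textbf{$n$-bounded} if $\rho_\mu\le n^2$, and $|\sigma|\le n$ wherever $\rho_\mu>0$.

\begin{lem}\label{l.lip}
If $\mu$ is $n$-bounded, then $\Hf^g[\mu]$ is locally Lipschitz.
Moreover, $e_\mu(0,0;t,x)=-x^2/t$ for $|x|>2nt$, and $\partial_xe_\mu(0,0;t,x)$ is bounded on $\{|x|\le2nt\}$.
\end{lem}
\begin{proof}
If a path $\eta$ from $(s,y)$ to $(t,x)$ has mean velocity $v$, then
\[
	|\eta|_\mu-d(s,y;t,x)=\int_s^t\dd r\,\big(\rho_\mu(r,\eta(r))-(\dot\eta-v)^2\big).
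\]
If $|v|>2n$, the integrand is negative a.e.\ where $\rho_\mu>0$.
In that case $e_\mu=d$, and the only geodesic is the straight line.

Let $h=\Hf^g[\mu]$, let $z$ be a maximizer for $h(t,x)$, and let $\eta$ be a geodesic from $(0,z)$ to $(t,x)$.
Suppose $\eta$ has mean speed greater than $2n$ on some $[s,t]$.
Then it is linear on $[s,t]$, and if $s>0$ it still has mean speed greater than $2n$ on a slightly longer interval.
So it is linear on $[0,t]$.
In all cases $|\eta(s)-x|\le V(t-s)$ for all $s$, where $V:=\max\{2n,|x-z|/t\}$.

Given $(t',x')$ with $\delta:=|t-t'|+|x-x'|\in(0,t/2)$, take $s:=t-2\delta$.
Then
\[
	h(t',x')\ge h(s,\eta(s))-\frac{(x'-\eta(s))^2}{t'-s}\ge h(t,x)-2n^2\delta-(2V+1)^2\delta.
\]
Since $V$ is locally bounded, $h$ is locally Lipschitz.
For the wedge at $0$, we have $V=2n$ on $\{|x|\le2nt\}$.
\end{proof}

For general $\mu$, define the \textbf{truncation} $\mu_n$ by restricting $\rho_\mu$ to $\{\rho_\mu\le n^2,\ |\sigma|\le n\}$.
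By dominated convergence, $\sup_x(\rho_\mu-\rho_{\mu_n})\to0$ in $L^{3/2}(\dd t)$.
Hence $\Hf^g[\mu_n]\to\Hf^g[\mu]$ uniformly.

\begin{prop}\label{p.forward}
For every $\mu\in\Msp$, the function $h=\Hf^g[\mu]$ is a weak solution on $(0,1)\times\R$ with $\Pi[h]\le\cost_\mu$.
Moreover, $\partial_x\Hf^g[\mu_n]\to\partial_xh$ in $L^4_\loc$.
\end{prop}
\begin{proof}
\textbf{Step 1. Bounding the excess.}
For a path $\eta$ from $(s,y)$ to $(t,x)$,
\[
	\frac{\dd}{\dd r}\frac{(x-\eta(r))^2}{t-r}=\Big(\dot\eta-\frac{x-\eta}{t-r}\Big)^2-\dot\eta^2,
\]
and $(x-\eta(r))^2/(t-r)\to0$ as $r\uparrow t$ by the Cauchy--Schwarz inequality.
Therefore
\[
	|\eta|_\mu-d(s,y;t,x)=\int_s^t\dd r\,\Big(\rho_\mu(r,\eta(r))-\Big(\dot\eta-\frac{x-\eta}{t-r}\Big)^2\Big).
\]
Together with \eqref{e.dpp}, this gives
\begin{equation}\label{e.excess}
	0\le\Delta_{t-s}(t,x)\le\int_s^t\dd r\sum_\xi\Big(\rho_\mu(r,\xi)-\Big(\sigma(r,\xi)-\frac{x-\xi}{t-r}\Big)^2\Big)_+.
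\end{equation}

\smallskip\noindent\textbf{Step 2. The $n$-bounded case.}
Let $\mu$ be $n$-bounded, so that $h$ is locally Lipschitz.
Fix a nonnegative $\theta\in C_c^\infty((0,1)\times\R)$, and for small $\tau$ put
\[
	D(\tau):=\iint\dd s\,\dd x\,\theta(s,x)\,\Delta_\tau(s+\tau,x).
\]
Insert \eqref{e.excess} and substitute $\alpha=s+\tau-r$ and $x=\xi+\alpha v$.
This gives
\[
	D(\tau)\le\int\dd r\sum_\xi\int_0^\tau\alpha\,\dd\alpha\int\dd v\,\theta(r+\alpha-\tau,\xi+\alpha v)\big(\rho_\mu(r,\xi)-(\sigma(r,\xi)-v)^2\big)_+.
\]
Only $|v|\le2n$ contributes, so \eqref{e.calib} yields
\begin{equation}\label{e.Dup}
	0\le D(\tau)\le\frac{\tau^2}2\int\theta\,\dd\cost_\mu+o(\tau^2).
\end{equation}

Next we expand $D(\tau)$.
Let $\bar h_s(\tau,x):=\HL_\tau[h(s)](x)$ and $\bar u_s:=\partial_x\bar h_s$.
By Lemma~\ref{l.local} and (H2), $\bar u_s(\tau,x)$ is bounded on the support of $\theta$, uniformly in small $\tau$, and converges a.e.\ to $u(s,x)$.
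Since $\partial_\tau\bar h_s=\frac14\bar u_s^2$, we get $D(\tau)=\tau\iint\theta\,(\partial_th-\frac14u^2)+o(\tau)$.
By \eqref{e.Dup} the first term vanishes, so $h$ is a weak solution.
Moving the time shift onto $\theta$ now gives
\[
	\iint\theta(s,x)h(s+\tau,x)=\iint\theta h+\tau\iint\theta\,\frac{u^2}4-\frac{\tau^2}2\iint\partial_t\theta\,\frac{u^2}4+O(\tau^3).
\]
On the other hand, the entropy inequality in (H1) gives, for a.e.\ $\tau$,
\[
	\iint\theta\,\frac{\bar u_s(\tau)^2}4\le\iint\theta\,\frac{u^2}4-\int_0^\tau\dd\tau'\iint\partial_x\theta\,\frac{\bar u_s(\tau')^3}{12}.
\]
Integrating in $\tau$, we obtain
\[
	\iint\theta(s,x)\bar h_s(\tau,x)\le\iint\theta h+\tau\iint\theta\,\frac{u^2}4-\frac{\tau^2}2\iint\partial_x\theta\,\frac{u^3}{12}+o(\tau^2).
\]
Subtracting, $D(\tau)\ge\frac12\tau^2\langle\Pi[h],\theta\rangle+o(\tau^2)$.
Comparison with \eqref{e.Dup} proves $\Pi[h]\le\cost_\mu$.

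\smallskip\noindent\textbf{Step 3. The general case.}
Let $h_n:=\Hf^g[\mu_n]$ and $u_n:=\partial_xh_n$.
By Step~2, $\Pi[h_n]\le\cost_\mu$.
Let $\chi=\chi_0^4$, where $\chi_0$ is a smooth cutoff with values in $[0,1]$, and let $M$ bound all $|h_n|$ on its support.
Apply \eqref{e.divcurl} to $h_n$ and $\bar h=0$ with $\varphi(k)=k+M$:
\[
	\frac1{48}\iint\chi_0^4u_n^4\le2MI(\mu)+C\iint\chi_0^3\big(u_n^2+|u_n|^3\big).
\]
By Young's inequality, $(u_n)$ is bounded in $L^4_\loc$.
Consequently $\int\chi\,\dd|\Pi[h_n]|\le2I(\mu)-\langle\Pi[h_n],\chi\rangle$ is bounded as well.
Now apply \eqref{e.divcurl} to $h_n$ and $h_m$ with $\varphi(k)=k$.
The result is
\[
	\iint\chi\,(u_n-u_m)^4\le C\sup|h_n-h_m|.
\]
So $(u_n)$ converges in $L^4_\loc$, necessarily to $\partial_xh$.
Both \eqref{e.hj} and the bound $\Pi[h_n]\le\cost_\mu$ pass to the limit.
\end{proof}

\subsection{From weak solutions to measures}
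The following lemma uses a Calder\'on--Zygmund stopping rule to convert an $L^1$ bound into a measure.

\begin{lem}\label{l.cover}
Let $\tau>0$, and let $a\le b$ be continuous functions on $\R$ with $\int(b-a)<\infty$.
Assume that $b(y)+y^2/\tau$ is convex and that the supremum in $\HL_\tau[b](x)$ is attained for every $x$.
Then there is $\nu\in\Msp$, supported in $[0,\tau/2]\times\R$, with
\[
	I(\nu)\le\frac{100}\tau\int(b-a),
\]
such that for every $x$ some $y'$ satisfies $\HL_\tau[b](x)\le a(y')+e_\nu(0,y';\tau,x)$.
\end{lem}
\begin{proof}
Scaling time, space, and height by the same factor, we may assume $\tau=1$.
Put $G_x(y):=b(y)-(x-y)^2$, and call $(x,y)$ a \emph{pair} if $y$ maximizes $G_x$.
For a pair, $b$ is touched from above at $y$ by a parabola.
Since $b(y)+y^2$ is convex, $b$ is differentiable at $y$ with $b'(y)=2(y-x)$, and
\begin{equation}\label{e.pair}
	0\le G_x(y)-G_x(y')\le2(y-y')^2\qquad\text{for all }y'.
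\end{equation}
For two pairs $(x,y)$ and $(\tilde x,\tilde y)$, adding the two instances of \eqref{e.pair} gives $0\le(x-\tilde x)(y-\tilde y)\le2(y-\tilde y)^2$.
If $y=\tilde y$, then $x=\tilde x$ by the formula for $b'(y)$.
Hence
\begin{equation}\label{e.pairs}
	|x-\tilde x|\le2|y-\tilde y|.
\end{equation}

Consider the maximal half-open dyadic intervals $A$ with $\int_A(b-a)>|A|^3$.
They are disjoint, they cover $\{b>a\}$ by continuity, and $\sum_A|A|^3\le\int(b-a)$.
By maximality, $\int_A(b-a)\le(2|A|)^3$.
So there is $y_A\in A$ with $(b-a)(y_A)\le8|A|^2$.

For each $A$ that contains the second coordinate of some pair, choose such a pair and let $x_A$ be its first coordinate.
Plant density $28|A|^2$ on the first half of the segment from $(0,y_A)$ to $(1,x_A)$.
Let $\rho_\nu$ be the supremum of these densities.
Then $I(\nu)\le\frac23\,28^{3/2}\sum_A|A|^3\le100\int(b-a)$.

Now let $(x,y)$ be a pair.
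If $b(y)=a(y)$, take $y'=y$.
Otherwise $y$ lies in some $A$, and $|x-x_A|\le2|A|$ by \eqref{e.pairs}.
Consider the path that follows the planted segment until time $1/2$ and then goes straight to $(1,x)$.
It has $\int\dot\eta^2=(x-y_A)^2+(x-x_A)^2$ and collects mass at least $14|A|^2$.
By \eqref{e.pair},
\[
	a(y_A)+e_\nu(0,y_A;1,x)\ge G_x(y_A)-8|A|^2-4|A|^2+14|A|^2\ge G_x(y)=\HL_1[b](x).\qedhere
\]
\end{proof}

\begin{defn}
A measure $\nu\in\Msp$ \textbf{dominates} $h$ if, for all $0<s<t<1$ and $x\in\R$, there is a path $\eta$ on $[s,t]$ with $\eta(t)=x$ and
\begin{equation}\label{e.dom}
	h(t,x)\le h(r,\eta(r))+\big|\eta|_{[r,t]}\big|_\nu\qquad\text{for all }r\in[s,t].
\end{equation}
We call $\eta$ a \textbf{dominating path}.
\end{defn}

For example, $\nu$ dominates $\Hf^g[\nu]$: take a geodesic from a maximizing $(0,z)$ to $(t,x)$.

\begin{prop}\label{p.dominate}
If $J_g(h)<\infty$, then some $\nu\in\Msp$ dominates $h$.
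\end{prop}
\begin{proof}
Let $\tau=1/n$ and $t_j=j\tau$.
For $3\le j\le n-1$ put
\[
	a_j:=\HL_{2\tau}[h(t_{j-2})],\qquad b_j:=\HL_\tau[h(t_{j-1})].
\]
These functions are continuous by \eqref{e.growth}.
By \eqref{e.hl} and the semigroup property of $\HL$,
\[
	h(t_{j-2})\le a_j\le b_j\le h(t_j),\qquad a_{j+1}=\HL_\tau[b_j]\quad(j\le n-2).
\]
The last supremum is attained, because $b_j(y)\le h(1,0)+y^2/(2\tau)$.
Proposition~\ref{p.key} gives $\int(b_j-a_j)\le2\tau\,\Pi_+[h]((t_{j-2},t_j)\times\R)$.
Apply Lemma~\ref{l.cover} to $(a_j,b_j)$ on $[t_j,t_{j+1}]$ for $3\le j\le n-2$, and let $\nu^n$ be the sum of the resulting measures.
Then $I(\nu^n)\le400\,\Ent_+(h)$.
By Theorem~\ref{t.ddv}(1), along a subsequence $e_{\nu^n}\to e_\nu$ in $\cE$ for some $\nu\in\Msp$.

Fix $0<s<t<1$ and $x$, and let $n$ be large.
Put $y_j:=x$ for $j=\lceil nt\rceil$.
Going down to $j=\lfloor ns\rfloor$, choose $y_j$ with
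\[
	a_{j+1}(y_{j+1})\le a_j(y_j)+e_{\nu^n}(t_j,y_j;t_{j+1},y_{j+1}).
\]
For $i<j$ in this range, the reverse triangle inequality and \eqref{e.basic} give
\begin{equation}\label{e.chain}
	h(t_{j-2},y_j)-h(t_i,y_i)\le e_{\nu^n}(t_i,y_i;t_j,y_j)\le C-\frac{(y_j-y_i)^2}{t_j-t_i},
\end{equation}
with $C$ independent of $n$.
Taking $j=\lceil nt\rceil$ and using Lemma~\ref{l.local}, we see that the $y_i$ are bounded uniformly in $n$.
Then \eqref{e.chain} gives $(y_j-y_i)^2\le C'(t_j-t_i)$.

Along a further subsequence, the linear interpolations of the $y_j$ converge uniformly to a continuous $\eta$ on $[s,t]$ with $\eta(t)=x$.
In the limit, \eqref{e.chain} becomes
\[
	h(r',\eta(r'))-h(r,\eta(r))\le e_\nu(r,\eta(r);r',\eta(r')),\qquad s\le r<r'\le t.
\]
Sum this over a partition $(r_i)$ of $[s,t]$.
By \eqref{e.basic}, the sums $\sum_i(\eta(r_i)-\eta(r_{i-1}))^2/(r_i-r_{i-1})$ are bounded, so $\eta\in H^1$.
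Summing instead over partitions of $[r,t]$ and using Theorem~\ref{t.ddv}(2) gives \eqref{e.dom}.
\end{proof}

\subsection{Locating the shocks}
In this subsection $h\in C((0,1]\times\R)$ satisfies \eqref{e.hl}; it is not assumed to be a weak solution.
For a path $\eta$ with domain in $(0,1)$, let $F_\eta(t):=h(t,\eta(t))+\int^t\dot\eta^2$.
By the Cauchy--Schwarz inequality, $F_\eta(t)-F_\eta(t-r)\ge\Delta_r(t,\eta(t))\ge0$.
So $F_\eta$ is nondecreasing, and $F_\eta'(t)\ge\rho_h(t,\eta(t))$ wherever the derivative exists.
In particular $\rho_h(\cdot,\eta(\cdot))$ is integrable, and
\begin{equation}\label{e.super}
	h(t,\eta(t))-h(s,\eta(s))\ge\int_s^t\dd r\,\big(\rho_h(r,\eta(r))-\dot\eta(r)^2\big).
\end{equation}

Given a point $(t,x)$ with $0<t<1$ and a velocity $\sigma$, write $p_r(s,y):=(t+rs,\,x+r(y+\sigma s))$ and
\begin{equation}\label{e.hr}
	h_r(s,y):=\frac{h(p_r(s,y))-h(t,x)}r+2\sigma y+\sigma^2s.
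\end{equation}
A direct computation gives, for points $q,q'$ with $q$ earlier than $q'$,
\begin{equation}\label{e.shear}
	h_r(q')-h_r(q)-d(q;q')=r^{-1}\big(h(p_r(q'))-h(p_r(q))-d(p_r(q);p_r(q'))\big).
\end{equation}
In particular $h_r$ satisfies \eqref{e.hl}.
If $u_\pm=-2(\sigma\pm\sqrt\beta)$, then $\beta=\frac1{16}(u_--u_+)^2$, and \eqref{e.shock} is equivalent to
\begin{equation}\label{e.blowup}
	h_r(s,y)\longrightarrow\hat h(s,y):=\beta s-2\sqrt\beta\,|y|\qquad\text{locally uniformly}.
\end{equation}

\begin{lem}\label{l.shock}
If \eqref{e.blowup} holds, then $r^{-1}\Delta_r(t,x+ry)\to(\sqrt\beta-|y|)_+^2$ locally uniformly in $y$.
In particular $\rho_h(t,x)=\beta$.
\end{lem}
\begin{proof}
By \eqref{e.shear}, $r^{-1}\Delta_r(t,x+ry)=h_r(0,y)-\HL_1[h_r(-1)](y)$.
Since $h_r(-1,\zeta)\le h_r(1,0)+\zeta^2/2$, the maximizers in the last term stay bounded.
So the limit is $\hat h(0,y)-\HL_1[\hat h(-1)](y)$.
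Here $\HL_1[\hat h(-1)](y)$ equals $-\beta-y^2$ for $|y|\le\sqrt\beta$, and equals $\hat h(0,y)$ otherwise.
\end{proof}

\begin{prop}\label{p.reconstruct}
Let $h\in C((0,1]\times\R)$ satisfy \eqref{e.hl}, have initial data $g$, and be dominated by $\nu\in\Msp$.
\begin{enumerate}
\item\label{p.rec.le} For a.e.\ $t$ we have $\rho_h(t,\cdot)\le\rho_\nu(t,\cdot)$. Thus $\rho_h$ defines a measure $\mu_h\in\Msp$ with $\mu_h\le\nu$.
\item\label{p.rec.shock} For a.e.\ $t$, every point $(t,x)$ with $\rho_h(t,x)>0$ is a non-entropy shock, and it lies on a path $\gamma$ of $\nu$ with $F'_\gamma(t)=\rho_h(t,x)$.
\item\label{p.rec.h} $\Hf^g[\mu_h]=h$.
\end{enumerate}
\end{prop}
\begin{proof}
List the paths of $\nu$ as $\gamma_1,\gamma_2,\ldots$, and put $m_N(t):=\sup_{i>N}\rho_\nu(t,\gamma_i(t))$, where the supremum is over the paths defined at $t$ and is $0$ if there are none.
Call $t\in(0,1)$ \emph{regular} if it has the following properties.
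\begin{itemize}
\item It is not an endpoint of the domain of any $\gamma_i$.
\item It is a Lebesgue point of every $m_N$, and $m_N(t)\to0$ as $N\to\infty$.
\item For every $\gamma=\gamma_i$ defined at $t$, the functions $\gamma$ and $F_\gamma$ are differentiable at $t$, and $t$ is a Lebesgue point of $\dot\gamma^2$, $\rho_\nu(\cdot,\gamma(\cdot))$, and $\rho_h(\cdot,\gamma(\cdot))$.
\end{itemize}
Almost every $t$ is regular.
At a regular time, each point $(t,x)$ lies on at most one of the $\gamma_i$, which we call $\gamma$ if it exists.

By \eqref{e.dom}, \eqref{e.basic}, and Lemma~\ref{l.local}, a dominating path of duration $O(r)$ that ends within $O(r)$ of $(t,x)$ stays within $O(\sqrt r)$ of $x$.
For fixed $N$ and small $r$, it therefore avoids all $\gamma_i\ne\gamma$ with $i\le N$.
Hence
\begin{equation}\label{e.off}
	\rho_\nu(t',\eta(t'))\le m_N(t')\quad\text{whenever such a path $\eta$ is not on $\gamma$ at time $t'$.}
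\end{equation}

\smallskip\noindent\textbf{Step 1. Proof of \eqref{p.rec.le}.}
Let $t$ be regular, and use a dominating path on $[t-r,t]$ that ends at $x$.
By \eqref{e.off},
\[
	\Delta_r(t,x)\le\int_{t-r}^t\dd t'\,\big(\rho_\nu(t',\gamma(t'))+m_N(t')\big),
\]
where the first term is absent if $\gamma$ does not exist.
So $\rho_h(t,x)\le\rho_\nu(t,x)+m_N(t)$.
Let $N\to\infty$.

\smallskip\noindent\textbf{Step 2. Proof of \eqref{p.rec.shock}.}
Let $t$ be regular and $\rho:=\rho_h(t,x)>0$.
By Step~1, $\gamma$ exists.
Put $\sigma:=\dot\gamma(t)$ and $\beta:=F_\gamma'(t)\ge\rho$, and define $h_r$ by \eqref{e.hr}.
By Lemma~\ref{l.shock}, it suffices to prove \eqref{e.blowup}.
In the new coordinates $\gamma$ becomes $\gamma_r(s):=r^{-1}(\gamma(t+rs)-x)-\sigma s$, and locally uniformly
\begin{equation}\label{e.ongamma}
	\gamma_r(s)\to0,\qquad h_r(s,\gamma_r(s))\to\beta s.
\end{equation}
Fix a box $[-R,R]^2$.
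All error terms below are uniform over $(s,y)$ in this box.

For the lower bound, apply \eqref{e.hl} from $(s',\gamma_r(s'))$ to $(s,y)$, where $s-s'=|y|/\sqrt\beta+\delta$ and $\delta>0$.
By \eqref{e.ongamma}, $h_r(s,y)\ge\hat h(s,y)-\beta\delta-o(1)$, and $\delta$ is arbitrary.

For the upper bound, we first show that paths avoiding $\gamma$ cannot compete.
For fixed $L>0$ and small $r$, we have for all $\zeta\in\R$
\[
	h_r(-L,\zeta)\le\frac{\zeta^2}L-\frac{\rho L}2,
	\qquad
	h_r(-L,\zeta)\le\frac{2\zeta^2}{3L}+2\beta L.
\]
The first bound follows from $\Delta_{rL}(t,x)\ge\rho rL/2$ and \eqref{e.shear}.
The second follows from \eqref{e.hl} between $(-L,\zeta)$ and $(L,\gamma_r(L))$, together with \eqref{e.ongamma}.
Average them with weights $1-3\kappa$ and $3\kappa$, where $\kappa>0$ is small and depends only on $\rho$ and $\beta$.
This gives $h_r(-L,\zeta)\le(1-\kappa)\zeta^2/L-\rho L/4$.
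If $\kappa L>R$, maximizing over $\zeta$ yields
\[
	\HL_{L+s}[h_r(-L)](y)\le\frac{y^2}{\kappa L/(1-\kappa)-s}-\frac{\rho L}4.
\]
We can therefore fix $L>R$ so large that, for all small $r$,
\begin{equation}\label{e.avoid}
	\HL_{L+s}[h_r(-L)](y)\le\hat h(s,y)\qquad\text{on the box}.
\end{equation}

Take a dominating path that starts at time $t-rL$ and ends at $p_r(s,y)$.
In the new coordinates, let $(s',\zeta)$ be its last point on $\gamma_r$, or its starting point if it never meets $\gamma_r$.
By \eqref{e.dom}, \eqref{e.off}, and \eqref{e.shear},
\[
	h_r(s,y)\le h_r(s',\zeta)+d(s',\zeta;s,y)+(L+R)m_N(t)+o(1),
\]
where the $d$ term is read as $0$ if $s'=s$.
If the path never meets $\gamma_r$, the first two terms add up to at most $\hat h(s,y)$, by \eqref{e.avoid}.
Otherwise $\zeta=\gamma_r(s')$, and by \eqref{e.ongamma} they add up to
\[
	\beta s-\beta(s-s')+d(s',\zeta;s,y)+o(1)\le\beta s-2\sqrt\beta\,|y-\zeta|+o(1)=\hat h(s,y)+o(1).
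\]
Letting $r\to0$ and then $N\to\infty$ proves \eqref{e.blowup}.

\smallskip\noindent\textbf{Step 3. Proof of \eqref{p.rec.h}.}
Write $e:=e_{\mu_h}$.
By \eqref{e.super},
\begin{equation}\label{e.super2}
	h(t,x)\ge h(s,y)+e(s,y;t,x),\qquad0<s<t<1.
\end{equation}
Let $(s,y)\to(0,z)$ along a sequence with $h(s,y)\to g(z)$.
This gives $h\ge\Hf^g[\mu_h]$ for $t<1$.

For the reverse inequality, fix $(T,X)$ with $T<1$, and for $0<t<T$ put
\[
	M(t):=\max_x\{h(t,x)+e(t,x;T,X)\}.
\]
The maximum is attained by Lemma~\ref{l.local} and \eqref{e.basic}.
Since $h(t,X)\le M(t)\le h(T,X)$, we have $M(t)\to h(T,X)$ as $t\uparrow T$.
If $x$ is a maximizer for $M(t)$ and $0<s<t$, then the reverse triangle inequality and domination give
\begin{equation}\label{e.M}
	M(t)-M(s)\le h(t,x)-\sup_y\{h(s,y)+e(s,y;t,x)\}\le\Delta_{t-s}(t,x)\le\int_s^tm_\nu.
\end{equation}
So $M-\int m_\nu$ is nonincreasing.
It follows that $M$ is differentiable a.e.\ and that $M(t)-M(s)\le\int_s^tM'$.

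We claim that $M'(t)\le0$ at every regular $t$ where it exists.
If $\rho_h(t,x)=0$, this is immediate from \eqref{e.M} and \eqref{e.rhoh}.
If $\rho_h(t,x)>0$, take $y=\gamma(s)$ in \eqref{e.M} and follow $\gamma$.
By Step~2,
\[
	M(t)-M(s)\le F_\gamma(t)-F_\gamma(s)-\int_s^t\dd r\,\rho_h(r,\gamma(r))=o(t-s).
\]
This proves the claim.
Hence $h(T,X)\le M(s)$ for all $s\in(0,T)$.

By Lemma~\ref{l.local}, the maximizers for $M(s)$ stay bounded as $s\downarrow0$.
If $z$ is a limit point, the initial condition gives $h(T,X)\le g(z)+e(0,z;T,X)\le\Hf^g[\mu_h](T,X)$.
The equality extends to time $1$ by continuity.
\end{proof}

\section{Proof of Theorems~\ref{t.main}, \ref{t.wedge}, \ref{t.general} and Corollaries~\ref{c.main}, \ref{c.wedge}}\label{s.proofs}

\subsection{Proof of Theorem~\ref{t.main}}
If $\Hf^g[\mu]=h$, then $h$ has initial data $g$, and $J_g(h)\le I(\mu)$ by Proposition~\ref{p.forward}.
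This proves $\ge$ in \eqref{e.main}.

Suppose $J_g(h)<\infty$.
By Propositions~\ref{p.dominate} and~\ref{p.reconstruct}, $\mu_h\in\Msp$ and $\Hf^g[\mu_h]=h$.
The description of $\rho_h$ in terms of shocks follows from Proposition~\ref{p.reconstruct}\eqref{p.rec.shock} and Lemma~\ref{l.shock}.
Since $\int(\sqrt\beta-|y|)_+^2\,\dd y=\frac23\beta^{3/2}$ and $\Delta_r\ge0$, applying that lemma at finitely many shocks at a time gives, for a.e.\ $t$,
\[
	\liminf_{r\downarrow0}\frac1{r^2}\int\dd x\,\Delta_r(t,x)\ge\frac23\sum_x\rho_h(t,x)^{3/2}.
\]
On the other hand, integrating \eqref{e.key} in time gives
\[
	\int_r^1\dd t\int\dd x\,\Delta_r(t,x)\le\frac{r^2}2\,\Ent_+(h).
\]
By Fatou's lemma, $I(\mu_h)\le\Ent_+(h)$.
This proves \eqref{e.main} and shows that $\mu_h$ is a minimizer.
By Proposition~\ref{p.forward}, $\Pi_+[h]\le\cost_{\mu_h}$.
The two measures have the same finite mass, so they are equal.

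Finally, let $\Hf^g[\mu]=h$.
Then $\mu$ dominates $h$, so $\mu\ge\mu_h$ by Proposition~\ref{p.reconstruct}\eqref{p.rec.le}.
If $\mu\ne\mu_h$, then $I(\mu)>I(\mu_h)$, which gives uniqueness.
Along each path $\gamma$ of $\mu$, \eqref{e.dpp} gives $F_\gamma'\ge\rho_\mu(\cdot,\gamma(\cdot))$ a.e.
By Proposition~\ref{p.reconstruct}\eqref{p.rec.shock} with $\nu=\mu$, for a.e.\ $t$ we get $\rho_\mu\le\rho_h$ at every non-entropy shock.
This completes Part~\eqref{t.main.compare}.
\qed

\subsection{Basic properties related to $Q$}\label{s.Q}
If $Q(\phi)<\infty$, then $\phi$ is integrable and uniformly continuous, so it vanishes at infinity.
Since $\frac14\phi'^2+\phi\ge|\phi'|\sqrt\phi$, the half-line $[b,\infty)$ contributes at least $\frac23\phi(b)^{3/2}$ to $Q(\phi)$.
Equality holds for $(\sqrt{\phi(b)}-(x-b))_+^2$, and the same is true on the left.
In particular
\begin{equation}\label{e.sup}
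	\sup\phi\le\big(\tfrac34Q(\phi)\big)^{2/3},
\end{equation}
and when $\Lambda$ is bounded, the infima of $Q$ in Section~\ref{s.intro} may be restricted to compactly supported functions.

The sublevel sets of $Q$ are compact under locally uniform convergence, and $Q$ is strictly convex where it is finite.
So $\phi_*$ exists and is unique when $\Ebm(\Lambda,f)<\infty$.
By cutting off and mollifying, any $\phi$ with $Q(\phi)<\infty$ is a uniform limit of nonnegative $\phi_n\in C_c^\infty(\R)$ with $Q(\phi_n)\to Q(\phi)$.

\begin{prop}\label{p.wedge}
Fix $z\in\R$.
\begin{enumerate}
\item\label{p.wedge.le} Let $\mu\in\Msp$ and $\phi:=e_\mu(0,z;1,\cdot)+(\cdot-z)^2$. Then $Q(\phi)\le I(\mu)$, and equality implies $e_\mu(0,z;\cdot,\cdot)=\Bk_z[\phi]$ on $(0,1]\times\R$.
\item\label{p.wedge.ex} If $Q(\phi)<\infty$, there is $\mu\in\Msp$ with $e_\mu(0,z;\cdot,\cdot)=\Bk_z[\phi]$ and $I(\mu)=Q(\phi)$.
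\end{enumerate}
\end{prop}
\begin{proof}
By translation, we may take $z=0$.
Let $g$ be the wedge, equal to $0$ at the origin and to $-\infty$ elsewhere.

\eqref{p.wedge.le}
Let $h:=\Hf^g[\mu]$, and let $h_n:=\Hf^g[\mu_n]$ for the truncations $\mu_n$.
By Lemma~\ref{l.lip}, Proposition~\ref{p.forward}, and Lemma~\ref{l.cone},
\[
	Q(h_n(1)+x^2)+\Ent_-(h_n)\le\Ent_+(h_n)\le I(\mu).
\]
Both terms on the left are lower semicontinuous along this sequence, the second because $\partial_xh_n\to\partial_xh$ in $L^4_\loc$.
So $Q(\phi)+\Ent_-(h)\le I(\mu)$.

If $Q(\phi)=I(\mu)$, then $\Ent_-(h)=0$.
Proposition~\ref{p.key}, applied to the time reversal of $h$, gives
\[
	h(s,x)=\min_y\Big\{h(t,y)+\frac{(x-y)^2}{t-s}\Big\},\qquad0<s<t<1.
\]
Since $h(t,y)\ge-y^2/t$, the minimizers stay bounded as $t\uparrow1$.
Therefore $h\ge\Bk_0[\phi]$, and the reverse inequality is \eqref{e.hl}.

\eqref{p.wedge.ex}
First let $\phi$ be smooth and supported in $[-c,c]$, and put $h:=\Bk_0[\phi]$.
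Completing the square in \eqref{e.bk} gives
\begin{equation}\label{e.bk2}
	h(t,x)=-\frac{x^2}t+\min_y\Big\{\phi(y)+\frac t{1-t}\Big(y-\frac xt\Big)^2\Big\}.
\end{equation}
So $h$ is continuous on $(0,1]\times\R$ and equals $-x^2/t$ for $|x|\ge ct$.
Also $0\le h+x^2/t\le4c^2t/(1-t)$, so $h$ has initial data $g$.
For $|x|\le ct$, the minimizer $y$ lies in $[-c,c]$, and $\partial_xh=\phi'(y)-2y$ wherever the derivative exists.
This is bounded, and it tends to $\phi'(x)-2x$ as $t\uparrow1$.
By (H1) and time reversal, $h$ is a weak solution with $\Ent_-(h)=0$.
Lemma~\ref{l.cone} gives $J_g(h)=Q(\phi)$, and Theorem~\ref{t.main} provides $\mu$.

For general $\phi$, take $\phi_n$ as above, with corresponding measures $\mu^n$.
Then $\Bk_0[\phi_n]\to\Bk_0[\phi]$ uniformly.
By Theorem~\ref{t.ddv}(1), a subsequence of $e_{\mu^n}$ converges to some $e_\mu$ with $I(\mu)\le Q(\phi)$, and $e_\mu(0,0;\cdot,\cdot)=\Bk_0[\phi]$.
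Part~\eqref{p.wedge.le} gives $I(\mu)=Q(\phi)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.wedge}}
Let $\mu$ satisfy the constraint in \eqref{e.wedge}, and put $\phi:=e_\mu(0,0;1,\cdot)+x^2$.
By Proposition~\ref{p.wedge}\eqref{p.wedge.le}, $I(\mu)\ge Q(\phi)\ge\Ebm(\Lambda,f)$.
When the last quantity is finite, Proposition~\ref{p.wedge}\eqref{p.wedge.ex} applied to $\phi_*$ shows that it is attained.

If $\mu$ is a minimizer, then both inequalities are equalities.
So $\phi=\phi_*$ and $e_\mu(0,0;\cdot,\cdot)=h_*$.
Then $\mu$ also minimizes \eqref{e.main} for $h_*$ and the wedge initial data.
By Theorem~\ref{t.main}\eqref{t.main.measure}, $\mu=\mu_{h_*}$.
\qed

\subsection{Proof of Theorem~\ref{t.general}}
\textbf{Step 1. From a measure to a family.}
Let $h=\Hf^g[\mu]$, and let $\zeta(t,x)$ be the smallest $z$ that maximizes $g(z)+e_\mu(0,z;t,x)$.
Limits of maximizers are maximizers, so $\zeta$ is lower semicontinuous, hence Borel.
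Let $\mu_z$ be the restriction of $\mu$ to $\{\zeta=z\}$.
Then $\sum_zI(\mu_z)\le I(\mu)$.

Fix $(t,x)$, put $z=\zeta(t,x)$, and take a geodesic from $(0,z)$ to $(t,x)$.
Let $p$ be a point on it at a positive time less than $t$.
Then
\[
	h(t,x)=g(z)+e_\mu(0,z;p)+e_\mu(p;t,x)\le h(p)+e_\mu(p;t,x)\le h(t,x).
\]
So $z$ is a maximizer for $p$, and every maximizer for $p$ is one for $(t,x)$.
It follows that $\zeta(p)=z$.
The geodesic therefore has the same length under $\mu_z$ as under $\mu$, and
\begin{equation}\label{e.split}
	h=\sup_{z\in Z}\{g(z)+e_{\mu_z}(0,z;\cdot,\cdot)\}.
\end{equation}
Put $\phi_z:=e_{\mu_z}(0,z;1,\cdot)+(\cdot-z)^2$.
By Proposition~\ref{p.wedge}\eqref{p.wedge.le},
\begin{equation}\label{e.splitcost}
	\sum_zQ(\phi_z)\le\sum_zI(\mu_z)\le I(\mu).
\end{equation}
This proves $\ge$ in \eqref{e.general}.

\smallskip\noindent\textbf{Step 2. From a family to a measure.}
Let $\sum_zQ(\phi_z)<\infty$.
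Take $\mu_z$ from Proposition~\ref{p.wedge}\eqref{p.wedge.ex}, and put
\[
	h_z:=g(z)+\Bk_z[\phi_z]=g(z)+e_{\mu_z}(0,z;\cdot,\cdot),\qquad h:=\sup_zh_z.
\]
Let $\nu$ have density $\sup_z\rho_{\mu_z}$.
Only countably many $\mu_z$ are nonzero, so $\nu\in\Msp$ and $I(\nu)\le\sum_zQ(\phi_z)$.

We check the hypotheses of Proposition~\ref{p.reconstruct}.
Each $h_z$ satisfies \eqref{e.hl}, so $h$ does.
Since $\Hf^g[0]\le h\le\Hf^g[\nu]$, the function $h$ has initial data $g$.
By \eqref{e.bk} and \eqref{e.sup}, $h_z\le\Hf^g[0]+(\frac34Q(\phi_z))^{2/3}$.
Thus, for each $\delta>0$, only finitely many $h_z$ exceed $\Hf^g[0]+\delta$ anywhere.
It follows that $h$ is a uniform limit of continuous functions, and that the supremum defining $h(t,x)$ is attained, say at $z$.
A $\mu_z$-geodesic $\eta$ from $(0,z)$ to $(t,x)$ satisfies
\[
	h(t,x)=h_z(r,\eta(r))+\big|\eta|_{[r,t]}\big|_{\mu_z}\le h(r,\eta(r))+\big|\eta|_{[r,t]}\big|_\nu.
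\]
So $\nu$ dominates $h$.
Proposition~\ref{p.reconstruct} gives $\Hf^g[\mu_h]=h$ and $I(\mu_h)\le\sum_zQ(\phi_z)$.
This proves $\le$ in \eqref{e.general}.

\smallskip\noindent\textbf{Step 3. Minimizers.}
By \eqref{e.basic}, the map $e_\mu\mapsto\Hf^g[\mu]$ is continuous on each sublevel set of $I$.
These sets are compact, so the left infimum in \eqref{e.general} is attained when finite.
For a minimizer $\mu$, the family from Step~1 is a minimizer on the right, and \eqref{e.splitcost} is an equality.
Hence $Q(\phi_z)=I(\mu_z)$ for every $z$.
By Proposition~\ref{p.wedge}\eqref{p.wedge.le} and \eqref{e.split}, $\Hf^g[\mu]=h:=\sup_z\{g(z)+\Bk_z[\phi_z]\}$.
By Theorem~\ref{t.main}\eqref{t.main.measure}, $\mu=\mu_h$.
Conversely, Step~2 turns every minimizing family into a minimizing measure of this form.
\qed

\subsection{Proof of Corollaries~\ref{c.main} and~\ref{c.wedge}}
The map $\Hf:e\mapsto\sup_z\{g(z)+e(0,z;\cdot,\cdot)\}$ need not be continuous on $\cE$, so we localize.
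Put $\kappa:=(1-a_0)/2$.
For $R\ge1$, let $\cE_R$ be the closed set of $e\in\cE$ such that
\[
	|(e-d)(0,z;t,x)|\le\kappa\max\{R,|z|,|x|\}^2\qquad\text{for all }z,x\in\R,\ t\in(0,1].
\]
For $e\in\cE_R$ and $(t,x)$ in a compact set, the supremum over $z$ may be restricted to a fixed bounded set.
So $\Hf$ is continuous from $\cE_R$ to $C((0,1]\times\R)$.
By \eqref{e.basic}, each sublevel set of the rate function lies in some $\cE_R$.

By Theorem~\ref{t.ddv}(1), there are $c,\eps_0>0$ such that, for $\eps\le\eps_0$,
\[
	\PP\Big[\sup_{|z|,|x|\le1,\ 0<t\le1}|(\cL_\eps-d)(0,z;t,x)|\ge\kappa/4\Big]\le\exp(-c\eps^{-3/2}).
\]
We have $(\cL_\eps-d)(0,\lambda z;t,\lambda x)=\lambda^2(\cL_{\eps/\lambda^2}-d)(0,z;t,x)$.
A union bound over $\lambda=2^jR$ gives
\begin{equation}\label{e.tail}
	\PP[\cL_\eps\notin\cE_R]\le\sum_{j\ge0}\exp(-c\,8^jR^3\eps^{-3/2}).
\end{equation}
The preimage of an open or closed set under $e\mapsto(e,\Hf(e))$ coincides on $\cE_R$ with an open or closed subset of $\cE$, respectively.
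Apply Theorem~\ref{t.ddv}(1) to that subset, use \eqref{e.tail}, and let $R\to\infty$.
This shows that $(\cL_\eps,\cH^g_\eps)$ satisfies the LDP, with the good rate function equal to $I(\mu)$ at $(e_\mu,\Hf^g[\mu])$ and to $\infty$ elsewhere.
Projecting onto the second coordinate and using \eqref{e.main} proves Corollary~\ref{c.main}\eqref{c.main.ldp}.

We prove Corollary~\ref{c.main}\eqref{c.main.shape} and Corollary~\ref{c.wedge} together, taking $g$ to be the wedge for the latter.
The event $\cT(r)$ corresponds to an open set that contains $(e_{\mu_*},\Hf^g[\mu_*])$.
Hence
\[
	\liminf_{\eps\to0}\eps^{3/2}\log\PP[\cT(r)]\ge-I(\mu_*).
\]
Let $C_r$ be the closed set defined by the constraint in $\cT(r)$, with $\le r$ in place of $<r$, together with $\sup_B|e-e_{\mu_*}|\ge r'$.
These sets decrease as $r\downarrow0$.
By the uniqueness of the minimizer in Theorem~\ref{t.main} or Theorem~\ref{t.wedge}, their intersection contains no point of rate at most $I(\mu_*)$.
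Since the rate function is good, its infimum over $C_{r_0}$ exceeds $I(\mu_*)$ for some $r_0>0$.
The LDP upper bound for $C_r\subset C_{r_0}$ now gives \eqref{e.shape}.
\qed

\begin{thebibliography}{BBMN10}

\bibitem[AMT26]{AMT} F.~Ancona, E.~Marconi, and L.~Talamini. On the structure of entropy dissipation and regularity for quasi-entropy solutions to 1d scalar conservation laws and to isentropic Euler system with $\gamma=3$. arXiv:2601.03739.

\bibitem[BBMN10]{BBMN} G.~Bellettini, L.~Bertini, M.~Mariani, and M.~Novaga. $\Gamma$-entropy cost for scalar conservation laws. \emph{Arch. Ration. Mech. Anal.} 195 (2010), 261--309.

\bibitem[Daf16]{Daf} C.~M. Dafermos. \emph{Hyperbolic Conservation Laws in Continuum Physics}. Fourth edition, Springer, 2016.

\bibitem[DDV24]{DDV} S.~Das, D.~Dauvergne, and B.~Vir\'ag. Upper tail large deviations of the directed landscape. arXiv:2405.14924.

\bibitem[DOV22]{DOV} D.~Dauvergne, J.~Ortmann, and B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022), 201--285.

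\bibitem[DOW04]{DOW} C.~De~Lellis, F.~Otto, and M.~Westdickenberg. Minimal entropy conditions for Burgers equation. \emph{Quart. Appl. Math.} 62 (2004), 687--700.

\bibitem[DT24]{DT} S.~Das and L.-C. Tsai. Solving marginals of the LDP for the directed landscape. arXiv:2405.17041. Numbering refers to the revised version.

\bibitem[Eva10]{Eva} L.~C. Evans. \emph{Partial Differential Equations}. Second edition, American Mathematical Society, 2010.

\bibitem[GH22]{GH} S.~Ganguly and M.~Hegde. Sharp upper tail estimates and limit shapes for the KPZ equation via the tangent method. Preprint, 2022.

\bibitem[Jen00]{Jen} L.~Jensen. \emph{Large deviations of the asymmetric simple exclusion process in one dimension}. PhD thesis, New York University, 2000.

\bibitem[LLY26]{LLY} Y.~Liu, Z.~Liu, and H.~Ying. Edge behavior of the KPZ fixed point under upper-tail conditioning. arXiv:2611.22770.

\bibitem[LO18]{LO} X.~Lamy and F.~Otto. On the regularity of weak solutions to Burgers' equation with finite entropy production. \emph{Calc. Var. Partial Differential Equations} 57 (2018). arXiv:1704.07633.

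\bibitem[LT25]{LT} Y.~Lin and L.-C. Tsai. Spacetime limit shapes of the KPZ equation in the upper tails. \emph{Comm. Math. Phys.} (2025).

\bibitem[LW22]{LW} Z.~Liu and Y.~Wang. A conditional scaling limit of the KPZ fixed point with height tending to infinity at one location. arXiv:2208.12215.

\bibitem[Mar22]{Mar} E.~Marconi. The rectifiability of the entropy defect measure for Burgers equation. \emph{J. Funct. Anal.} 283 (2022). arXiv:2004.09932.

\bibitem[MQR21]{MQR} K.~Matetski, J.~Quastel, and D.~Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021), 115--203.

\bibitem[NQR20]{NQR} M.~Nica, J.~Quastel, and D.~Remenik. One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} 8 (2020), e63.

\bibitem[Pan94]{Pan} E.~Yu. Panov. Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy. \emph{Math. Notes} 55 (1994), 517--525.

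\bibitem[QT21]{QT} J.~Quastel and L.-C. Tsai. Hydrodynamic large deviations of TASEP. arXiv:2104.04444.

\bibitem[Spi25]{Spi} D.~Spivak. One-point large deviations of the directed landscape geodesic. arXiv:2503.09486.

\bibitem[Var04]{Var} S.~R.~S. Varadhan. Large deviations for the asymmetric simple exclusion process. In \emph{Stochastic Analysis on Large Scale Interacting Systems}, Adv. Stud. Pure Math. 39 (2004), 1--27.

\end{thebibliography}

\end{document}
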